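\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\sma}{\wedge}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\aC}{\mathcal{C}}
\newcommand{\aD}{\mathcal{D}}
\newcommand{\aE}{\mathcal{E}}
\newcommand{\aP}{\mathcal{P}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\LK}{L_{K(n)}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Tor}{Tor}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{notn}[thm]{Notation}
\newtheorem{cons}[thm]{Construction}
\newtheorem*{ter}{Terminology}
\makeatletter\let\c@equation\c@thm\makeatother
\renewcommand{\theequation}{\thethm}

\begin{document}

\title{Hodge-to-de Rham degeneration at all finite chromatic heights}
\author{Claude}
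\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the noncommutative Hodge-to-de Rham spectral sequence
degenerates for every smooth and proper category over a Lubin--Tate
spectrum, both integrally and with coefficients in Morava $K$-theory.
The analogue at height zero is Kaledin's theorem, and the analogue at
infinite height is false. We deduce degeneration over an arbitrary
commutative ring spectrum at each of its points of finite positive
height, and integral degeneration over complex $K$-theory. The proof
uses the geometric fixed points of topological Hochschild homology for
all the subgroups $C_{p^k}$ of the circle, and compares them on a test
algebra of one greater height.
\end{abstract}

\maketitle

\section{Introduction}

Cyclotomic structures were invented to compute algebraic $K$-theory,
and they have since become the main source of Frobenius operators in
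noncommutative geometry. Their best known application there is the
degeneration theorem. Let $\aC$ be a smooth and proper category, linear
over a commutative ring spectrum $R$. Its relative Hochschild homology
$THH^R(\aC)$ is a perfect $R$-module with an action of the circle group
$\bT$. The homotopy fixed point spectral sequence of this action is the
noncommutative Hodge-to-de Rham spectral sequence. Kontsevich and
Soibelman~\cite{KS} conjectured that it degenerates when $R$ is a field
of characteristic zero. Kaledin~\cite{Kaledin} proved this by extending
the method of Deligne and Illusie~\cite{DI}, and Mathew~\cite{Mathew}
showed that the proof comes down to the cyclotomic Frobenius. In
characteristic $p$, Hodge-to-de Rham degeneration fails already for
surfaces~\cite{Mumford}, and even for varieties that lift to the Witt
vectors~\cite{Petrov}.

For ring spectra these two cases are the ends of an infinite scale,
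with the Morava $K$-theories in between. Blumberg and
Mandell~\cite{BM} developed the theory of geometric fixed points on
commutative ring cyclotomic spectra in order to construct, with
Yuan~\cite{BMY}, Frobenius operators relative to ring spectrum bases.
The spectral Fukaya categories of Floer homotopy theory are among their
motivating examples. A Lubin--Tate spectrum of height $n$ is an
unfavorable base for this purpose: its $C_p$-Tate construction is
$K(n)$-acyclic~\cite{HS}, so a Frobenius operator over it says nothing
at height $n$. This leaves two questions.
\begin{enumerate}
\item Does the spectral sequence degenerate with coefficients in a
Morava $K$-theory of height $0<n<\infty$?
\item Does it degenerate integrally over complex $K$-theory, and over
the Lubin--Tate spectra?
\end{enumerate}
We answer both questions affirmatively, at all primes and all finite
positive heights, with no further hypothesis on $\aC$.

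\begin{ter}
A spectrum $Y$ with $\bT$-action is \emph{degenerate} if
$\pi_*Y^{h\bT}\to\pi_*Y$ is surjective. For the complex oriented
spectra in the statements below, this is equivalent to the collapse at
$E_2$ of the homotopy fixed point spectral sequence
(Lemma~\ref{lem:deg}). A \emph{Morava $K$-theory} of a Lubin--Tate
spectrum $E$ is the quotient of $E$ by a regular system of parameters
of $\pi_0E$.
\end{ter}

\begin{main}[Degeneration at height $n$]\label{main:E}
Let $E$ be the Lubin--Tate spectrum of a formal group of height
$1\le n<\infty$ over a perfect field of characteristic $p$, and let $K$
be a Morava $K$-theory of $E$. If $\aC$ is a smooth and proper
$E$-linear category, then
\[
THH^E(\aC)\qquad\text{and}\qquad THH^E(\aC)\sma_E K
\]
are degenerate. So is $THH^E(\aC)\sma F$ for every finite spectrum $F$.
\end{main}

In particular, the Hochschild homology and the periodic homology of
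$\aC$ with coefficients in $K$ have the same dimension:
\[
\dim_{K_*}\pi_*\bigl(THH^E(\aC)\sma_EK\bigr)
=\dim_{K_*((t))}\pi_*\bigl(THH^E(\aC)\sma_EK\bigr)^{t\bT}.
\]
Degeneration with coefficients in $K$ also implies that the circle
action on $THH^E(\aC)\sma_EK$ can be trivialized. We do not know
whether the action on $THH^E(\aC)$ itself can always be trivialized.

By the chromatic Nullstellensatz~\cite{BSY}, every commutative ring
spectrum that is not $K(n)$-acyclic maps to a Lubin--Tate spectrum of
height $n$. The theorem therefore applies over any base.

\begin{main}\label{main:R}
Let $\aC$ be a smooth and proper category over a commutative ring
spectrum $R$.
\begin{enumerate}
\item For $E$ and $K$ as above and any map of commutative ring spectra
$R\to E$, both $THH^R(\aC)\sma_RE$ and $THH^R(\aC)\sma_RK$ are
degenerate.
\item If $R=KU$, then $THH^{KU}(\aC)$ is degenerate, as is its
reduction modulo any integer.
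\item If $R=\bS$, then $K(n)\sma THH(\aC)$ is degenerate for every
prime and every $1\le n<\infty$.
\end{enumerate}
\end{main}

Kaledin's argument spreads $\aC$ out and moves to a prime that is large
compared with the range of degrees of its Hochschild homology. Neither
step is available for Theorem~\ref{main:E}, since $E$ fixes the prime
and its modules are periodic. The closest earlier results that we know
concern coefficients in characteristic $p$: there, degeneration follows
from a lift to the sphere or from a lift modulo $p^2$ together with a
degree bound~\cite{Kaledin,Mathew}, and Devalapurkar~\cite{Dev} relaxes
the bound for varieties that lift to truncated Brown--Peterson spectra.
We know of no earlier general result at a finite positive height.

Our proof goes up one height. The category $\aC$ has a proper but
singular model over the connective cover $e$ of $E$. Its topological
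Hochschild homology $X$ is a module over the commutative ring
cyclotomic spectrum $THH(e)$. We construct a $THH(e)$-algebra whose
Tate construction is the ring of functions on a small neighborhood of a
point of height $n+1$. For every large $k$, this neighborhood contains
a point of height $n$ at which the Euler class has exact order $p^k$ in
the formal group. Chromatic purity shows that the singularities of the
model miss the neighborhood, so $X$ defines a coherent sheaf on it.
Geometric $C_{p^k}$ fixed points find a copy of $THH^E(\aC)$, with its
circle action, inside this sheaf along the $k$th torsion divisor. A
nonzero differential would give the sheaf an associated prime on each
of these divisors, and it has only finitely many.

Several of the ideas come from elsewhere. The last step is a form of
Dwork's trick, as used for Breuil--Kisin modules in~\cite[4.3]{BMS}.
The idea that errors supported on a special fiber disappear on a
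suitable analytic neighborhood underlies the refined topological
Hochschild homology of Efimov and Scholze (see~\cite{MW}), although we
use no results of that theory. Our test algebras are quotients of
Hochschild homology relative to Wilson spaces, a device of Hahn, Raksit
and Wilson~\cite{HRW} that Zha~\cite{Zha} has applied to higher
redshift. The class $v_{n+1}$ appears in them by the mechanism of Hahn
and Wilson~\cite{HW}.

Section~\ref{sec:frob} studies the geometric fixed points.
Section~\ref{sec:main} states the two technical results,
Theorems~\ref{thm:test} and~\ref{thm:fin}, and deduces
Theorems~\ref{main:E} and~\ref{main:R} from them.
Sections~\ref{sec:fin} and~\ref{sec:test} prove those two results.

\subsection*{Technical conventions}
Commutative means $E_\infty$, and an algebra is otherwise an
$E_1$-algebra. A $\bT$-spectrum is a spectrum with a Borel action of
$\bT$. Modules and algebras over a commutative ring $\bT$-spectrum are
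taken in $\bT$-spectra, and rings such as $MU$ and $E$ carry the
trivial action. A ring spectrum is even if its odd homotopy groups
vanish.

Categories are small, stable and idempotent complete. An $R$-linear
category is smooth and proper if it is dualizable. It is then the
category $\Perf(\Gamma)$ of perfect modules over an $R$-algebra
$\Gamma$ that is perfect over both $R$ and $\Gamma\sma_R\Gamma^{\op}$
\cite[\S3]{AG}. We write $THH^R(\aC)=THH(\aC)\sma_{THH(R)}R$.

We let $v_j\in\pi_*MU$ be the coefficient of $y^{p^j}$ in the
$p$-series $[p](y)$, so that $v_0=p$, and we put
$I_n=(v_0,\dots,v_{n-1})$. The coefficients of $[p](y)$ below degree
$p^j$ lie in $I_j$, and $v_1,v_2,\dots$ are part of a set of polynomial
generators of $\pi_*MU_{(p)}$. The ideal generated by $I_n$ in the
homotopy of a complex orientable commutative ring spectrum does not
depend on the orientation.

We use the following results throughout.
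\begin{enumerate}
\item[(a)] $THH$ is a symmetric monoidal functor from categories to
cyclotomic spectra, and it takes Verdier sequences (up to idempotent
completion) to cofiber sequences. The trace
$\mathbf K\to THH^{h\bT}$ from algebraic $K$-theory is lax symmetric
monoidal. See \cite{BMloc,BGT,AMN}.
\item[(b)] For an $MU$-module $Y$ and $n\ge1$, we have
$\LK Y\simeq Y[v_n^{-1}]^{\wedge}_{I_n}$. If $\pi_*Y$ is finitely
generated over a noetherian $\pi_*MU$-algebra, the same formula
computes the homotopy groups of $\LK Y$. See \cite{GM}.
\item[(c)] The quotient of an even commutative ring spectrum by a
sequence of homotopy classes admits an algebra structure over it
\cite{HWq}; the regular case is in \cite{Angeltveit}.
\item[(d)] If a ring spectrum $J$ is $K(n)$- and $K(n+1)$-acyclic, then
$\mathbf K(J)$ is $K(n+1)$-acyclic. This is the purity theorem of
\cite{LMMT,CMNN}, together with the fact that a $K(j)$-acyclic ring
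spectrum is $T(j)$-acyclic \cite[2.3]{LMMT}.
\item[(e)] In a noetherian ring, if $x$ lies in the Jacobson radical
and $x,y$ is a regular sequence, then so is $y,x$.
\end{enumerate}

\section{Geometric fixed points and the iterated Frobenius}
\label{sec:frob}

This section isolates the part of the cyclotomic structure that
survives at height $n$. The result we need is
Proposition~\ref{prop:retract}.

Let $\lambda$ be the standard representation of $\bT$, let
$t\in\pi_{-2}MU^{h\bT}$ be its Euler class, and let $y_k=[p^k](t)$ be
the Euler class of $\lambda^{p^k}$. For an $MU$-module $Y$, put
\[
Y^{[j]}=F(S(j\lambda)_+,Y)^{h\bT}\simeq Y^{h\bT}/t^j .
\]
This functor is lax symmetric monoidal and preserves filtered colimits.
We have $Y^{[1]}\simeq Y$ and $Y^{h\bT}\simeq\lim_j Y^{[j]}$, so the
homotopy groups of $Y^{h\bT}$ are derived $t$-complete. Derived
complete modules are closed under images and cokernels, and such a
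module is zero if it is zero modulo $t$. The same remarks apply with
any even commutative ring spectrum in place of $MU$.

\begin{lem}\label{lem:deg}
Let $Y$ and $Y'$ be modules with $\bT$-action over even commutative
ring spectra.
\begin{enumerate}
\item $Y$ is degenerate if and only if its homotopy fixed point
spectral sequence collapses at $E_2$.
\item If $Y'$ is degenerate and some map of $\bT$-spectra $Y\to Y'$ is
injective on homotopy groups, then $Y$ is degenerate.
\end{enumerate}
\end{lem}

\begin{proof}
The spectral sequence is that of the tower $Y^{[j]}$. It has
$E_2=(\pi_*Y)[t]$ and $t$-linear differentials. If $Y$ is degenerate,
every class of $\pi_*Y$ is a permanent cycle, so it collapses. If it
collapses, the maps in the tower are surjective on homotopy groups, and
then so is $Y^{h\bT}\to Y$. In (ii), the map of $E_2$-terms is
injective, so a first nonzero differential for $Y$ would give one
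for~$Y'$.
\end{proof}

Degenerate $\bT$-spectra are also closed under retracts, shifts and
products.

For a $\bT$-spectrum $Y$ and $k\ge1$, define
\[
Y^{\tau k}=(Y^{hC_{p^{k-1}}})^{tC_p}.
\]
This is the geometric $C_{p^k}$ fixed point spectrum of the Borel
complete equivariant spectrum associated with $Y$. We make it a
$\bT$-spectrum through the isomorphism $\bT\cong\bT/C_{p^k}$. The
functor $(-)^{\tau k}$ is exact and lax symmetric monoidal, and there
is a natural map of $\bT$-spectra $Y^{h\bT}\to Y^{\tau k}$ with trivial
action on the source. When $Y$ is an $MU$-module, the Gysin sequence of
$\bT/C_{p^k}=S(\lambda^{p^k})$ identifies $Y^{hC_{p^k}}$ with
$Y^{h\bT}/y_k$, and the Tate construction inverts the Euler class of
$\lambda^{p^{k-1}}$. Thus
\begin{equation}\label{eq:tau}
Y^{\tau k}\simeq Y^{h\bT}[y_{k-1}^{-1}]/y_k .
\end{equation}

In the genuine equivariant setting of~\cite{BM}, the next map is the
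composite of $Y\simeq\Phi^{C_{p^k}}Y$ with Borel completion. We give a
direct construction.

\begin{lem}\label{lem:frob}
On bounded below cyclotomic spectra there is a lax symmetric monoidal
natural map of $\bT$-spectra $\varphi_k\colon Y\to Y^{\tau k}$.
\end{lem}

\begin{proof}
Let $\varphi_1\colon Y\to Y^{tC_p}$ be the cyclotomic Frobenius, and
let $k\ge2$. The Tate orbit lemma~\cite[I.2.1]{NS} says that
$(Y_{hC_p})^{tC_p}=0$ for bounded below $Y$. Applying it repeatedly
gives $(Y_{hC_p})^{hC_{p^{k-2}}}\simeq Y_{hC_{p^{k-1}}}$ and then
$(Y_{hC_p})^{\tau(k-1)}=0$. Hence the lax symmetric monoidal map
\[
Y^{\tau k}=(Y^{hC_p})^{\tau(k-1)}\longrightarrow(Y^{tC_p})^{\tau(k-1)}
\]
is an equivalence. Define $\varphi_k$ by composing
$(\varphi_1)^{\tau(k-1)}\circ\varphi_{k-1}$ with its inverse.
\end{proof}

\begin{notn}\label{notn:model}
Let $E$ and $\aC=\Perf(\Gamma)$ be as in Theorem~\ref{main:E}. Write
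$L$ for the residue field of $\pi_0E$ and $\fm$ for its maximal ideal,
and fix a unit $u\in\pi_2E$. Put
\[
e=\tau_{\ge0}E,\quad \gamma=\tau_{\ge0}\Gamma,\quad
A=THH(e),\quad X=THH(\gamma),\quad X'=THH(\gamma^{\op}).
\]
\end{notn}

The $e$-algebra $\gamma$ satisfies $\gamma[u^{-1}]=\Gamma$. Its
homotopy is finitely generated over the regular noetherian ring
$\pi_*e=(\pi_0E)[u]$, so $\gamma$ is a perfect $e$-module. Tensoring
over $\gamma$ therefore defines a functor
$\Perf(\gamma^{\op})\otimes_e\Perf(\gamma)\to\Perf(e)$. It induces a
map of connective cyclotomic $A$-modules
\[
\ev\colon X'\sma_AX\longrightarrow A .
\]
Write $X_E=X\sma_AE=THH^E(\aC)$, and define $X'_E$ similarly. Since
$\aC$ is dualizable, these are perfect $E$-modules, and $\ev$ induces a
perfect pairing between them.

\begin{lem}\label{lem:etale}
The map of commutative ring $\bT$-spectra $A\to E$ is a
$K(n)$-equivalence.
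\end{lem}

\begin{proof}
We have $\LK e\simeq E$, so $\LK A$ is the tensor $\bT\otimes E$ in
$K(n)$-local commutative ring spectra. The space of maps from $E$ to
any $K(n)$-local commutative ring spectrum is discrete
\cite[5.0.2]{Lurie}. It therefore agrees with its free loop space, and
so $\bT\otimes E\simeq E$.
\end{proof}

If $Y$ is an $A$-module, then $Y^{\tau k}$ is an $A$-module through
$\varphi_k$. By Lemma~\ref{lem:etale}, $\LK Y^{\tau k}$ is then an
$E$-module with $\bT$-action.

\begin{prop}\label{prop:retract}
For every $A$-module $Y$ and every $k\ge1$, the $\bT$-spectrum
$X_E\sma_E\LK Y^{\tau k}$ is a retract of $\LK(X\sma_AY)^{\tau k}$.
\end{prop}

\begin{proof}
For a bounded below cyclotomic $A$-module $N$, the map $\varphi_k$ and
the lax monoidal structure give
\[
\eta_N\colon N\sma_AY^{\tau k}\longrightarrow
N^{\tau k}\sma_{A^{\tau k}}Y^{\tau k}\longrightarrow(N\sma_AY)^{\tau k}.
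\]
Because $\varphi_k$ is natural and lax monoidal, the composite
\[
X'\sma_AX\sma_AY^{\tau k}\xrightarrow{\eta_X}
X'\sma_A(X\sma_AY)^{\tau k}\xrightarrow{\eta_{X'}}
(X'\sma_AX\sma_AY)^{\tau k}\xrightarrow{\ev}Y^{\tau k}
\]
is $\ev\sma1$. Put $\hat Y=\LK Y^{\tau k}$. The last two maps give by
adjunction a map from $(X\sma_AY)^{\tau k}$ to the $K(n)$-local
spectrum $F_A(X',\hat Y)\simeq F_E(X'_E,\hat Y)$. Localizing this map
and $\eta_X$ gives
\[
X_E\sma_E\hat Y\longrightarrow\LK(X\sma_AY)^{\tau k}
\longrightarrow F_E(X'_E,\hat Y).
\]
The composite is induced by the perfect pairing $\ev$, so it is an
equivalence.
\end{proof}

\section{Test algebras and Theorems~\ref{main:E} and~\ref{main:R}}
\label{sec:main}

We now state the two technical results and deduce the main theorems
from them.

We first reduce to a convenient $E$. By the chromatic
Nullstellensatz~\cite{BSY}, there is a map of commutative ring spectra
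from $E\sma MU$ to a Lubin--Tate spectrum $E'$ of height $n$ with
algebraically closed residue field. The map $\pi_0E\to\pi_0E'$ is a map
of regular local rings of dimension $n$. The image of $\fm$ generates
the maximal ideal, since both maximal ideals are generated by $I_n$.
The map is therefore faithfully flat, and $K\sma_EE'$ is a Morava
$K$-theory of $E'$. By Lemma~\ref{lem:deg}.(ii), it suffices to prove
Theorem~\ref{main:E} over $E'$. So, except in the proof of
Theorem~\ref{main:R}, we assume from now on that $L$ is algebraically
closed and that $E$, hence also $e$, is a commutative $MU$-algebra.

\begin{thm}[Test algebras]\label{thm:test}
There are a commutative ring $\bT$-spectrum $B$ and maps of commutative
ring $\bT$-spectra $A\to B\leftarrow MU$ with the following property.
For each $r\ge1$ there is an even $B$-algebra $Q$ with
\[
\pi_*Q^{h\bT}=\Lambda[\beta^{\pm1}],\qquad|\beta|=2,
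\]
where $\Lambda$ is a commutative noetherian $t$-adically complete ring
and $\Lambda/t=\pi_0Q$. After moving $t$ and the $v_j$ to degree zero
with powers of $\beta$, we have:
\begin{enumerate}
\item Every $v_j$ lies in $t\Lambda$, and $v_{n+1}$ is a unit multiple
of $t$.
\item There is a regular sequence $t,z_0,\dots,z_n$ in $\Lambda$,
generating a proper ideal, such that $v_i=t^{r+1}\epsilon_iz_i$ for
$0\le i\le n$. Here each $\epsilon_i$ divides a power of $t$, and
$\epsilon_n=1$.
\end{enumerate}
\end{thm}

We call $Q$ a \emph{test algebra of order $r$}. The locus
$z_0=\dots=z_n=0$ in $\Lambda[t^{-1}]$ has height $n+1$, and increasing
$r$ shrinks the neighborhood of it that $\Lambda[t^{-1}]$ describes.

\begin{thm}[Coherence]\label{thm:fin}
There is an $r\ge1$, depending on $\aC$, such that for a test algebra
$Q$ of order $r$, the module $\pi_*(X\sma_AQ)^{h\bT}[t^{-1}]$ is
finitely generated over $\Lambda[t^{-1},\beta^{\pm1}]$.
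\end{thm}

Theorem~\ref{thm:fin} is proved in Section~\ref{sec:fin}, and
Theorem~\ref{thm:test} in Section~\ref{sec:test}. For the rest of this
section fix $r$ and $Q$ as in Theorem~\ref{thm:fin}, and put
\[
D_k=\LK B^{\tau k},\qquad Z_k=\LK Q^{\tau k}.
\]
Then $Z_k$ is an algebra over the commutative ring $\bT$-spectrum
$D_k$. The latter receives two maps of commutative ring $\bT$-spectra:
one from $MU$, through $B$, and one from $E$, through $\varphi_k$ and
Lemma~\ref{lem:etale}. These maps need not be compatible. But they give
two orientations of $D_k^{h\bT}$, so
\begin{equation}\label{eq:ideal}
\text{$I_n\subset\pi_*MU$ and $\fm\subset\pi_0E$ generate the same
ideal of $\pi_*D_k^{h\bT}$.}
\end{equation}

\begin{lem}\label{lem:flat}
For $k>r$, the ring $Z_k$ is even and $\pi_0Z_k$ is faithfully flat
over $\pi_0E$.
\end{lem}

\begin{proof}
Put $q=p^n$ and $\bar\Lambda=\Lambda/(z_0,\dots,z_{n-1})$. By (e), the
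sequence $z_0,\dots,z_{n-1}$ is regular in $\Lambda$, and $t,z_n$ is
regular in $\bar\Lambda$. In $\bar\Lambda$ we have $I_n=0$ and
$v_n=t^{r+1}z_n$. The coefficients of $[p](y)$ below degree $pq$ are
multiples of $v_n$, and all of its coefficients are multiples of $t$.
Thus
\begin{equation}\label{eq:pseries}
[p](y)=t\,y^q\bigl(t^rz_n\,f(y)+y^{pq-q}g(y)\bigr),
\end{equation}
where $f,g\in\bar\Lambda[[y]]$ are units and $f(0)=1$. In particular
$y_j\in t^{j+1}\bar\Lambda$ for all $j$. Since $k>r$, it follows that
\[
y_k=t^{r+1}y_{k-1}^q\,h,\qquad
h=z_nf(y_{k-1})+t^{-r}y_{k-1}^{pq-q}g(y_{k-1})\equiv z_n\pmod t .
\]
So $t,h$ is a regular sequence generating a proper ideal. By (e), $h$
is a nonzero divisor and the ring $O=(\bar\Lambda/h)[t^{-1}]$ is
nonzero.

In $O$, the elements $z_n$ and $y_{k-1}^{pq-q}$ are unit multiples of
each other. We claim that they are units. Modulo a prime of $O$
containing $z_n$, equation~\eqref{eq:pseries} reads
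$y_{j+1}=t\,y_j^{pq}g(y_j)$. By induction from $y_0=t$, no $y_j$ lies
in that prime. This contradicts the fact that $y_{k-1}$ does, and
proves the claim.

Inverting $y_{k-1}$ inverts $t$, and makes $v_i$ a unit multiple of
$z_i$ for $i\le n$. We have therefore shown that
$v_0,\dots,v_{n-1},y_k$ is a regular sequence in
$\Lambda[y_{k-1}^{-1}]$, with nonzero quotient $O$ in which $v_n$ is a
unit. Let $\hat\Lambda$ be the $I_n$-adic completion of
$\Lambda[y_{k-1}^{-1},v_n^{-1}]$. By (e), the sequence
$y_k,v_0,\dots,v_{n-1}$ is regular in $\hat\Lambda$. By~\eqref{eq:tau}
and (b), $Z_k$ is even, with $\pi_0Z_k=\hat\Lambda/y_k$.

By~\eqref{eq:ideal}, $\fm\cdot\pi_0Z_k=I_n\cdot\pi_0Z_k$. This is a
proper ideal of depth $n$, contained in the Jacobson radical of a
noetherian ring. The Koszul complex on $n$ generators of $\fm$
therefore has no higher homology with coefficients in $\pi_0Z_k$. That
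is, $\Tor_{>0}^{\pi_0E}(L,\pi_0Z_k)=0$. The local criterion gives
flatness, which is faithful because $O\ne0$.
\end{proof}

\begin{lem}\label{lem:dwork}
Let $V$ be a finite cell $MU$-module with trivial action. For all
sufficiently large $k$, the $\bT$-spectrum $X_E\sma_EZ_k\sma_{MU}V$ is
degenerate.
\end{lem}

\begin{proof}
Put $Y=X\sma_AQ\sma_{MU}V$ and $M=\pi_*Y^{h\bT}[t^{-1}]$. By
Theorem~\ref{thm:fin} and induction on the cells of $V$, the module $M$
is finitely generated over the noetherian ring
$\Lambda[t^{-1},\beta^{\pm1}]$. It has finitely many associated primes.
Since $y_j$ divides $y_{j+1}$, for each prime there is at most one $k$
such that it contains $y_k$ but not $y_{k-1}$. So for large $k$,
multiplication by $y_k$ is injective on $M[y_{k-1}^{-1}]$.

By~\eqref{eq:tau}, the map $Y^{h\bT}[y_{k-1}^{-1}]\to Y^{\tau k}$ is
then surjective on homotopy groups. These groups are finitely
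generated, so by (b) the map remains surjective after
$K(n)$-localization. It is a map of $\bT$-spectra with trivial action
on the source. Hence $\LK Y^{\tau k}$ is degenerate.
Proposition~\ref{prop:retract}, applied to the $A$-module
$Q\sma_{MU}V$, exhibits $X_E\sma_EZ_k\sma_{MU}V$ as a retract of it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:E} from
Theorems~\ref{thm:test} and~\ref{thm:fin}]
By Lemma~\ref{lem:flat}, for $k>r$ and any $E$-module $Y$, the map
$Y\to Y\sma_EZ_k$ is injective on homotopy groups. By
Lemma~\ref{lem:deg}.(ii), to prove that $Y$ is degenerate it suffices
to prove that $Y\sma_EZ_k$ is degenerate for one such $k$.

For $Y=X_E\sma F$ with $F$ a finite spectrum, including $F=\bS$, this
is Lemma~\ref{lem:dwork} with $V=MU\sma F$.

For $Y=X_E\sma_EK$, take $V=MU/(v_0,\dots,v_{n-1})$, and use (c) to
give $V$ and $K$ algebra structures. Both $Z_k\sma_{MU}V$ and
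$K\sma_EZ_k$ are then $D_k$-algebras. The ideal in~\eqref{eq:ideal}
maps to zero in the homotopy fixed points of each of them, so each
element of that ideal acts nullhomotopically on their modules. It
follows that, as a $D_k$-module,
\[
K\sma_EZ_k\sma_{MU}V
\]
is both a finite wedge of shifts of $Z_k\sma_{MU}V$ and a finite wedge
of shifts of $K\sma_EZ_k$. Thus $X_E\sma_EK\sma_EZ_k$ is a retract of a
finite wedge of shifts of $X_E\sma_EZ_k\sma_{MU}V$. For large $k$ it is
degenerate by Lemma~\ref{lem:dwork}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:R}]
Base change preserves smooth and proper categories and commutes with
relative $THH$, so (i) follows from Theorem~\ref{main:E}.

For (ii), let $Y$ be $THH^{KU}(\aC)$ or its reduction modulo an
integer. Its homotopy groups are finitely generated, so
$Y\to\prod_pY\sma_{KU}KU^{\wedge}_p$ is injective on them. Each
$KU^{\wedge}_p$ is a Lubin--Tate spectrum, so each factor is degenerate
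by Theorem~\ref{main:E}. Now apply Lemma~\ref{lem:deg}.(ii).

Part (iii) follows from (i), because the spectrum $K(n)$ is a retract
of $K$.
\end{proof}

\section{Singular models and the proof of Theorem~\ref{thm:fin}}
\label{sec:fin}

The algebra $\gamma$ is proper over $e$ but usually not smooth, so
$\ev$ has no coevaluation. In this section we show that it has one up
to a power of $t$ after tensoring with a test algebra of large order.
We begin by bounding the failure of smoothness.

\begin{lem}\label{lem:bimod}
For some $m$, the bimodule map $u^m\colon\Sigma^{2m}\gamma\to\gamma$
factors through a perfect $\gamma\sma_e\gamma^{\op}$-module.
\end{lem}

\begin{proof}
Write $\gamma$ as a filtered colimit of perfect bimodules. Since
$\Gamma=\gamma[u^{-1}]$ is a perfect $\Gamma$-bimodule, there is a map
$P\to\gamma$ from a perfect bimodule such that $P[u^{-1}]\to\Gamma$ has
a section. Let $P'$ be the cofiber of $P\to\gamma$. Then the composite
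$\gamma\to P'\to P'[u^{-1}]$ is null.

The terms of the bar resolution of $\gamma$ are perfect connective
bimodules. So the bimodule mapping spectrum $F(\gamma,-)$ commutes with
filtered colimits of bimodules that are uniformly bounded above. The
cofibers of the maps $u^j\colon P'\to\Sigma^{-2j}P'$ are uniformly
bounded above, because $P'$ is perfect over $e$. Therefore
\[
F(\gamma,P')[u^{-1}]\simeq F(\gamma,P'[u^{-1}]).
\]
It follows that some $u^m$ annihilates $\gamma\to P'$, and so
$u^m\colon\Sigma^{2m}\gamma\to\gamma$ lifts to~$P$.
\end{proof}

\begin{cons}
Let $\aP=\Perf(\gamma)\otimes_e\Perf(\gamma^{\op})$ be the category of
perfect bimodules. Let $\aD$ be the thick subcategory of bimodules
generated by $\aP$ and $\gamma$. Because $\gamma$ is perfect over $e$,
the category $\aD$ is a monoidal $e$-linear category under
$\sma_\gamma$, it contains $\aP$ as a two-sided ideal, and it acts on
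$\Perf(\gamma)$. Let $\aE$ be the idempotent completion of $\aD/\aP$.
This is again a monoidal $e$-linear category. By (a) we have a cofiber
sequence of $A$-modules
\begin{equation}\label{eq:verdier}
X\sma_AX'\longrightarrow THH(\aD)\longrightarrow THH(\aE),
\end{equation}
in which the last two terms are $A$-algebras. The algebra $THH(\aD)$
acts on $X$, and the restriction of this action to $X\sma_AX'$ is
$1\sma\ev$.
\end{cons}

\begin{lem}\label{lem:purity}
There is an $r\ge1$ such that, for a test algebra $Q$ of order $r$, the
element $t^r$ annihilates $\pi_*(THH(\aE)\sma_AQ)^{h\bT}$.
\end{lem}

\begin{proof}
The unit generates $\aE$, so $\aE\simeq\Perf(J)$ for an $e$-algebra
$J$. By Lemma~\ref{lem:bimod}, $u$ is nilpotent in $\pi_*J$. For
$j\ge1$ the class $v_j$ is a multiple of $u$ in $\pi_*e$, so $J$ is
$K(j)$-acyclic by (b). By (d), the ring spectrum $\mathbf K(\aE)$ is
$K(n+1)$-acyclic. The trace gives a ring map from it to the
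$MU$-algebra
\[
U=(THH(\aE)\sma_AB)^{h\bT},
\]
so $U$ is $K(n+1)$-acyclic as well. By (b), inverting $v_{n+1}$ kills
the compact $U$-module $U/(v_0,\dots,v_n)$. Choose $r\ge1$ so that
$v_{n+1}^r$ is null on this module. Then $v_{n+1}^r$ is null on
$N/(v_0,\dots,v_n)$ for every $U$-module $N$. Note that $U$, and
therefore $r$, does not depend on $Q$.

Let $Q$ have order $r$, and put $Y=THH(\aE)\sma_AQ$. Then $Y^{[r+1]}$
is a module over $U$ and over $Q^{[r+1]}$. The classes $v_0,\dots,v_n$
vanish in $\pi_*Q^{[r+1]}=(\Lambda/t^{r+1})[\beta^{\pm1}]$. So, as an
$MU$-module, $Y^{[r+1]}$ is a retract of $Y^{[r+1]}/(v_0,\dots,v_n)$.
Hence $v_{n+1}^r$ annihilates $\pi_*Y^{[r+1]}$, and so does $t^r$, by
Theorem~\ref{thm:test}.(i).

Put $M=\pi_*Y^{h\bT}$. Since $M/t^{r+1}M$ embeds in $\pi_*Y^{[r+1]}$,
we have $t^rM=t^{r+1}M$. The module $t^rM$ is derived $t$-complete, so
it is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fin}]
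Take $r$ and $Q$ as in Lemma~\ref{lem:purity}, and put
$M=\pi_*(X\sma_AQ)^{h\bT}$. By~\eqref{eq:verdier} and the lemma, the
class $t^r\cdot1\in\pi_0(THH(\aD)\sma_AQ)^{h\bT}$ lifts to a class
\[
c\in\pi_0(X\sma_AX'\sma_AQ)^{h\bT}.
\]
The action of $THH(\aD)$ on $X$ and the multiplication of $Q$ then give
\begin{equation}\label{eq:coev}
t^rx=(1\sma\ev)(c\cdot x)\qquad\text{for all }x\in M .
\end{equation}

Write $X$ as a filtered colimit of $A$-modules $X_\alpha$, each built
from finitely many shifts of $A\sma\bT_+$. The functor $(-)^{[r+1]}$
preserves filtered colimits. So for some $\alpha$, the image of $c$ in
$\pi_0(X\sma_AX'\sma_AQ)^{[r+1]}$ comes from
$\pi_0(X_\alpha\sma_AX'\sma_AQ)^{[r+1]}$. By~\eqref{eq:coev}, the image
of $t^rM$ in $\pi_*(X\sma_AQ)^{[r+1]}$ lies in the image of
$\pi_*(X_\alpha\sma_AQ)^{[r+1]}$.

This last module is finitely generated over the noetherian ring
$\Lambda[\beta^{\pm1}]$, since $(X_\alpha\sma_AQ)^{[r+1]}$ is built from
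finitely many shifts of $Q$. As $M/t^{r+1}M$ embeds in
$\pi_*(X\sma_AQ)^{[r+1]}$, we conclude that $t^rM/t^{r+1}M$ is finitely
generated. Lift a finite set of generators to $t^rM$. The cokernel of
the resulting map from a finite free module is derived $t$-complete and
vanishes modulo $t$, so it is zero. Thus $t^rM$ is finitely generated,
and so is $M[t^{-1}]$ over $\Lambda[t^{-1},\beta^{\pm1}]$.
\end{proof}

\section{Construction of the test algebras and the proof of
Theorem~\ref{thm:test}}
\label{sec:test}

We obtain $B$ as the Hochschild homology of $e$ relative to a large
polynomial base, and $Q$ as a quotient of a periodic version of $B$.
Recall that $L$ is algebraically closed and that $e$ is a commutative
$MU$-algebra.

For $j\ge1$, write $v_j=a_ju^{p^j-1}$ in $\pi_*e$, with
$a_j\in\pi_0e$. By Lubin--Tate theory,
$\pi_0e=W(L)[[a_1,\dots,a_{n-1}]]$ and $a_n$ is a unit.

We use Wilson's theorem~\cite{Wilson,RW}: for $j\ge0$, the integral
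homology of the identity component of $\Omega^\infty\Sigma^{2j}MU$ is a
polynomial ring on generators of even degree, with finitely many in
each degree.

\begin{cons}
Let $\Theta$ be the wedge of $n-1$ copies of $MU$ and one copy of
$\Sigma^2MU$. It has only even cells, and the spectrum of units
$gl_1e$ has only even homotopy groups. So there is a map
$\Theta\to gl_1e$ that sends the bottom cells to
$1+a_1,\dots,1+a_{n-1}$ and $u$. Together with the orientation and the
canonical map from the spherical Witt vectors \cite[\S5.2]{Lurie}, it
gives a map of commutative ring spectra
\[
S_0=\bS_{W(L)}\sma MU\sma(\Omega^\infty\Theta)_+\longrightarrow e .
\]
Here $\pi_0S_0=W(L)[\zeta_1^{\pm1},\dots,\zeta_{n-1}^{\pm1}]$, and
$\zeta_i$ maps to $1+a_i$. Let $S$ be the completion of $S_0$ at
$(p,\zeta_1-1,\dots,\zeta_{n-1}-1)$. The map above factors through $S$,
and we put
\[
B=THH^S(e).
\]
This is a commutative ring $\bT$-spectrum under both $A$ and $S$, and
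hence under~$MU$.
\end{cons}

The map $S\to e$ is an isomorphism on $\pi_0$. By Wilson's theorem,
$\pi_*S$ is a polynomial ring over $\pi_0e$ with finitely many
generators in each positive even degree. These generators may be chosen
to include $v_1,v_2,\dots$ and the bottom class of
$\Omega^\infty\Sigma^2MU$. The latter maps to $u$, and we also call it
$u$. Subtracting a multiple of a power of $u$ from each of the other
generators, we get
\[
\pi_*S=(\pi_0e)[u,f_\alpha],
\]
where the $f_\alpha$ generate the kernel of $\pi_*S\to\pi_*e$. Among
them are the classes
\[
f_j=v_j-a_ju^{p^j-1},\qquad j\ge1 .
\]

\begin{lem}\label{lem:poly}
The ring $\pi_*B$ is concentrated in even degrees and is free over
$\pi_*e$. Its quotient $H=\pi_*B/(p,a_1,\dots,a_{n-1},u)$ is a graded
polynomial ring over $L$. In $\pi_*B^{h\bT}$ we have $f_j=t\mu_j$,
where the image $\bar\mu_j$ of $\mu_j$ in $H$ is nonzero and of
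positive degree.
\end{lem}

\begin{proof}
The multiplicative K\"unneth spectral sequence for $e\sma_Se$ has
$E^2$-term the exterior algebra over $\pi_*e$ on classes
$\sigma f_\alpha$ of filtration one, so it collapses. The square of
each $\sigma f_\alpha$ has even degree and filtration at most one, so
it has filtration zero. It lies in the augmentation ideal, so it is
zero. Thus $\pi_*(e\sma_Se)$ is exterior. The K\"unneth spectral
sequence for $B=e\sma_{e\sma_Se}e$ then has $E^2$-term the divided
power algebra on classes $\sigma^2f_\alpha$ of even total degree. It
collapses, which proves the first assertion. It also shows that the
image of each $\sigma^2f_\alpha$ in $H$ is nonzero.

The class $f_j$ maps to zero in $\pi_*B$, so $f_j=t\mu_j$ in
$\pi_*B^{h\bT}$. The image of $\mu_j$ in $\pi_*B$ is
$\pm\sigma^2f_j$ by \cite[A.4.1]{HW}. (Both classes are represented by
the loop of nullhomotopies of $f_j$ obtained by rotating a
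nullhomotopy in $e$.) This proves the last assertion.

It remains to show that $H$ is polynomial. The pinch map of the circle
makes $H$ a connected commutative Hopf algebra of finite type over $L$.
By Borel's structure theorem \cite[7.11]{MM}, it suffices to show that
$H$ has no nonzero nilpotent elements.

The calculation above applies to $L$ in place of $e$. It shows that
$\pi_*THH^S(L)$ has a filtration whose associated graded is the divided
power algebra on the double suspensions of
$p,a_1,\dots,a_{n-1},u$ and the $f_\alpha$. The map
$H\to\pi_*THH^S(L)$ is injective on associated graded rings, hence
injective. The same calculation gives $THH^{S_0}(L)\simeq THH^S(L)$. So
it suffices to show that $\pi_*THH^{S_0}(L)$ is a domain.

We have $THH^{S_0}(L)\simeq THH(L)\sma_{C}L$, where
$C=THH(S_0)\sma_{S_0}L$. The map
$THH(\bS_{W(L)})\to\bS_{W(L)}$ is a $p$-adic equivalence, and the
calculation of $THH$ for commutative Thom spectra~\cite{Schlichtkrull}
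gives an equivalence of augmented commutative $L$-algebras
\[
C\simeq L\sma(SU\times\Omega^\infty\Sigma\Theta)_+ .
\]
By B\"okstedt periodicity \cite[\S5]{HM}, $\pi_*THH(L)$ is a polynomial
ring $L[\mu]$ with $|\mu|=2$. Filtering $THH(L)$ by its connective
covers gives a multiplicative spectral sequence
\[
L[\mu]\otimes_LH_*(BSU\times\Omega^\infty\Sigma^2\Theta;L)
\Longrightarrow\pi_*THH^{S_0}(L).
\]
By Wilson's theorem, the left side is polynomial on generators of even
degree. So the spectral sequence collapses, and its abutment is a
domain.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:test}]
Fix $r\ge1$ and put $q=p^n$. Let $MUP$ be periodic complex cobordism, a
commutative $MU$-algebra with homotopy ring
$(\pi_*MU)[\beta^{\pm1}]$. Put
\[
B'=B\sma_{MU}MUP\sma\bS[z_0,\dots,z_n],
\]
where $\bS[z_0,\dots,z_n]=\Sigma^\infty_+\mathbb N^{n+1}$ and $\bT$
acts only on $B$. We move all classes to degree zero using $\beta$.
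Thus $\pi_0B'$ is the ungraded ring $(\pi_*B)[z_0,\dots,z_n]$. In
$\Pi=\pi_0(B')^{h\bT}$ we have
\begin{equation}\label{eq:vj}
v_j=a_ju^{p^j-1}+t\mu_j\qquad(j\ge1).
\end{equation}
Define elements of $\Pi$ by
\begin{gather*}
b_0=p,\qquad b_i=a_i+u^{q-p^i}\mu_i\quad(0<i<n),\\
b_n=a_n+\mu_n,\qquad w=a_{n+1}u^{pq-q}+\mu_{n+1}.
\end{gather*}

Next we choose coordinates on $H$. By Lemma~\ref{lem:poly}, the affine
space with coordinate ring $H$ has an $L$-point $x$, with finitely many
nonzero coordinates, at which $\bar\mu_n$ and $\bar\mu_{n+1}$ are both
nonzero. These polynomials are homogeneous of positive degree and $L$
is algebraically closed. So after rescaling $x$ by the grading, we may
assume that $\bar\mu_n(x)=-\bar a_n$, where $\bar a_n\in L^\times$ is
the residue class of $a_n$. Now forget the grading, and make a linear
change of variables so that $H=L[s_1,s_2,\dots]$ and
$x=(1,0,0,\dots)$. The restriction of $\bar a_n+\bar\mu_n$ to the
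$s_1$-axis is nonzero at the origin and zero at $x$. Hence
\[
\kappa=\bigl(H/(s_2,s_3,\dots,\bar a_n+\bar\mu_n)\bigr)
[\bar\mu_{n+1}^{-1}]
\]
is a nonzero finite-dimensional $L$-algebra.

Lift $s_2,s_3,\dots$ to $\Pi$, and consider the sequence
\begin{equation}\label{eq:seq}
t-u^{q-1};\quad b_i-t^{r+1}z_i\ \ (0\le i<n);\quad
s_2,s_3,\dots;\quad b_n-t^rz_n .
\end{equation}
By (c), the quotient of $(B')^{h\bT}[w^{-1}]$ by this sequence is an
algebra over $(B')^{h\bT}$. Let $Q$ be its base change along
$(B')^{h\bT}\to B'$. This is a $B$-algebra. Its underlying spectrum is
the quotient of $B'[w^{-1}]$ by the images of the
elements~\eqref{eq:seq}, in which $t$ becomes zero.

We check that these images form a regular sequence. The first is
$-u^{q-1}$, a nonzero divisor in $\pi_0B'$. The quotient by it has a
filtration with $q-1$ quotients, each isomorphic to $\pi_0B'/u$. On
each of these, the remaining elements act as
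\[
p,a_1,\dots,a_{n-1};\quad s_2,s_3,\dots;\quad a_n+\mu_n ,
\]
and $w$ acts as $\mu_{n+1}$. This sequence is regular by
Lemma~\ref{lem:poly} and our choice of coordinates. So $Q$ is even, and
the powers of $u$ filter $\pi_0Q$ with $q-1$ quotients isomorphic to
$\kappa[z_0,\dots,z_n]$. In particular $\pi_0Q$ is noetherian, and
$z_0,\dots,z_n$ is a regular sequence in it with nonzero quotient.

Since $Q$ is even, $\Lambda=\pi_0Q^{h\bT}$ is $t$-adically complete,
$t$ is a nonzero divisor in it, and $\Lambda/t=\pi_0Q$. The image of
$\Pi[w^{-1}]$ in $\Lambda$ is central and dense, so $\Lambda$ is
commutative. It is noetherian because it is complete and $\Lambda/t$ is
noetherian. The sequence $t,z_0,\dots,z_n$ is regular and generates a
proper ideal.

Finally, the elements~\eqref{eq:seq} vanish in $\Lambda$. In particular
$t=u^{q-1}$ there, and~\eqref{eq:vj} becomes
\begin{align*}
v_i&=u^{p^i-1}b_i=t^{r+1}u^{p^i-1}z_i&&(0\le i<n),\\
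v_n&=t\,b_n=t^{r+1}z_n,\\
v_j&=t\,(a_ju^{p^j-q}+\mu_j)&&(j>n).
\end{align*}
For $j=n+1$ the last line reads $v_{n+1}=tw$, and $w$ is a unit. These
are properties (i) and (ii).
\end{proof}

\end{document}
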